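\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Non-Uniqueness, Decay of Connectivity, and Discontinuity at the Uniqueness Threshold\\ for Percolation on Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Bernoulli bond percolation on Cayley graphs of one-ended hyperbolic groups. As the density crosses a value $p_u$, the number of infinite clusters drops from infinity to one. For planar lattices in the hyperbolic plane, Benjamini and Schramm showed that the infinite cluster is already unique at $p_u$.

We show that the opposite happens in higher dimensions. On every Cayley graph of a cocompact lattice of ${\mathbb H}^d$, $d\geq3$, there are infinitely many infinite clusters at $p_u$. The same holds for every hyperbolic group whose boundary is connected and has no local cut points. Some of these groups have positive first $\ell^2$-Betti number.

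We also prove that, at $p_u$, the smallest connection probability between vertices at distance $n$ is exponentially small in $n$. As a result, the two-point function is discontinuous at $p_u$. The proof adapts an idea of Broman and Camia from fractal percolation, with a large sphere as the lattice and the neighboring spheres as an enhancement.
\end{abstract}

\section{Introduction and Main Results}

The subject of this paper is Bernoulli bond percolation on the Cayley graph $G=(V,E)$ of an infinite group $\Gamma$ with respect to a finite symmetric generating set. Each edge is open with probability $p$ and closed otherwise, independently of the other edges, and $\P_p$ is the law of the configuration. The connected components of the open subgraph are called clusters. We write $d_G$ for the graph distance and $o$ for the identity of $\Gamma$.

Let $\theta(p)$ be the probability that the cluster of $o$ is infinite, and let $\tau_p(u,v)$ be the probability that $u$ and $v$ are in the same cluster. The model has two thresholds,
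\begin{align*}
p_c&:=\inf\{p:\theta(p)>0\},\\
p_u&:=\inf\{p:\text{$\P_p$-a.s.\ there is exactly one infinite cluster}\}.
\end{align*}
The number of infinite clusters is a.s.\ constant and equal to $0$, $1$ or $\infty$ (see~\cite{LP}), and it equals $1$ for every $p>p_u$~\cite{HP}.

The question of what happens \emph{at} $p_u$ goes back to Benjamini and Schramm~\cite{BS1}, and the answer depends on the graph. There is uniqueness at $p_u$ on nonamenable, planar, one-ended transitive graphs~\cite{BS2}. Non-uniqueness was proved by Schonmann~\cite{Sch} for the product of a regular tree with ${\mathbb Z}$, by Peres~\cite{Pe} for nonamenable products, and by Lyons and Schramm~\cite{LS} for groups with property (T). Gaboriau and Tucker-Drob~\cite{GT} found further algebraic criteria, and Hutchcroft and Pan~\cite{HuP} treated groups with an amenable wq-normal subgroup of exponential growth.

These results leave out a basic family of examples, the cocompact lattices of the hyperbolic space ${\mathbb H}^d$ with $d\geq3$. Such a group is not planar, does not have property (T), and contains neither a product of two infinite groups nor an amenable subgroup of exponential growth. Like every one-ended hyperbolic group it satisfies $p_c<p_u<1$, by theorems of Hutchcroft~\cite{H2} and of Babson and Benjamini~\cite{BB}. To our knowledge, the number of infinite clusters at $p_u$ has not been determined for these lattices.

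There is a reason to expect the plane to be exceptional. In ${\mathbb H}^2$, distinct infinite clusters are kept apart by infinite dual paths. At $p_u$ the dual model is critical, and it has no such paths. In higher dimensions the separating objects are surfaces. The spheres of $G$ approximate the boundary at infinity at finer and finer scales, much as the generations of Mandelbrot's fractal percolation subdivide a cube. In that model, Broman and Camia~\cite{BC} proved that separating surfaces are still present at their critical point when the subdivision parameter is large.

We work under the following hypothesis. Recall that a local cut point is a point whose removal disconnects one of its connected open neighborhoods.

\medskip
\noindent{\bf H}: The group $\Gamma$ is word-hyperbolic, and its boundary is nonempty, connected and without local cut points.
\medskip

\begin{theorem}\label{thm-main}
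If {\bf H} holds, then on every Cayley graph of $\Gamma$ there are $\P_{p_u}$-a.s.\ infinitely many infinite clusters.
\end{theorem}

A sphere of dimension at least two has no local cut points, so the theorem answers the question raised above.

\begin{corollary}
Let $d\geq3$, and let $\Gamma$ be a cocompact lattice of ${\mathbb H}^d$ or the fundamental group of a closed negatively curved $d$-manifold. Then every Cayley graph of $\Gamma$ has a.s.\ infinitely many infinite clusters at $p_u$.
\end{corollary}

\noindent{\bf Remark.} By a theorem of Bowditch~\cite{Bow}, {\bf H} holds for every one-ended hyperbolic group that is not virtually a surface group and does not split over a two-ended subgroup. It holds with high probability for random groups of density less than $1/2$, whose boundary is the Menger curve~\cite{DGP}. The planar case shows that the condition on local cut points cannot be dropped.

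\medskip
\noindent{\bf Remark.} Non-uniqueness at $p_u$ has been conjecturally linked to the vanishing of the first $\ell^2$-Betti number; see~\cite{HuP}. Let $\Gamma$ be the fundamental group of a compact hyperbolic $3$-manifold $M$ with nonempty totally geodesic boundary. The boundary of $\Gamma$ is a Sierpi\'nski carpet (see~\cite{KK}), so {\bf H} holds. On the other hand, $M$ is aspherical and homotopy equivalent to a $2$-complex, so the first $\ell^2$-Betti number of $\Gamma$ is at least $-\chi(M)=-\chi(\partial M)/2>0$. Hence non-uniqueness at $p_u$, even on all Cayley graphs of a group, does not force this number to vanish.

\medskip
We obtain Theorem~\ref{thm-main} from a quantitative statement. As in~\cite{H1}, let
\[
\kappa_p(n):=\min\{\tau_p(u,v):d_G(u,v)\leq n\}.
\]
This sequence is supermultiplicative by the Harris inequality, so that
\begin{equation}\label{gamma}
\gamma(p):=\lim_{n\to\infty}\kappa_p(n)^{1/n}=\sup_{n\geq1}\kappa_p(n)^{1/n}.
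\end{equation}

\begin{theorem}\label{thm-decay}
If {\bf H} holds, then there is a $c=c(G)>0$ such that $\kappa_p(n)\leq e^{-cn}$ for all $n\geq1$ and all $p\leq p_u$.
\end{theorem}

Above $p_u$, connection probabilities are bounded below by $\theta(p_u)^2$. The transition is therefore discontinuous in the following sense.

\begin{corollary}\label{cor-jump}
If {\bf H} holds, then $\gamma$ is discontinuous at $p_u$, and there are vertices $u,v$ for which $p\mapsto\tau_p(u,v)$ is discontinuous at $p_u$.
\end{corollary}

The plan of the proof comes from~\cite{BC}. There, one conditions on an extremely unlikely configuration of the first generations, so that generation $k$ becomes a large lattice model. The other generations then act on this model as an enhancement or a diminishment in the sense of~\cite{AG}, which moves it strictly off criticality with no change in $p$. Our lattice is the sphere of radius $k$ in $G$. We show that, if $\gamma(p)=1$, then the edges outside the sphere provide long connections near every point of it, and the edges just inside the sphere are an enhancement that glues these connections together. This yields a finite-size condition which implies uniqueness and survives a small decrease of $p$.

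Other ingredients are borrowed as well. To exploit the enhancement we use the cluster-merging method of Benjamini and Tassion~\cite{BT} in place of a differential inequality. Excluding a phase at its threshold through a finite-size condition is classical~\cite{BGN}. Sprinkling in the scale rather than in the intensity was used by Jego and Lupu~\cite{JL} for the Brownian loop soup. The step specific to our setting is Lemma~\ref{lemma-climb}, which shows that long connections far outside the sphere must send branches back to it.

\section{The Self-Similar Structure of $G$}\label{sec-geom}

From now on we assume {\bf H}. The letters $c,C$ denote positive constants whose value may change from line to line, $\Delta$ is the degree of $G$, and $B_G(v,R)$ is a closed ball for $d_G$. The facts on hyperbolic groups that we use without further reference can be found in~\cite{BH,Gr}.

Let $Z$ be the boundary of $\Gamma$. The Gromov product
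\[
(x|y)_w:=\tfrac12\big(d_G(w,x)+d_G(w,y)-d_G(x,y)\big)
\]
extends to $x,y\in V\cup Z$ and satisfies, for some $\delta<\infty$,
\begin{equation}\label{hyp}
(x|y)_w\geq\min\{(x|u)_w,(u|y)_w\}-\delta .
\end{equation}
We fix a visual metric $\rho$ on $Z$. This means that, for some $a>0$, $\rho(\xi,\eta)$ is within a constant factor of $e^{-a(\xi|\eta)_o}$. We write $B(\xi,r)$ for open balls in $Z$, and $A(\xi,r,r'):=\{\eta:r\leq\rho(\xi,\eta)\leq r'\}$. A set is $r$-separated if its points are at mutual distances at least $r$.

The \emph{level} of a vertex is $|v|:=d_G(o,v)$. We put $t_j:=e^{-aj}$ and $t(v):=t_{|v|}$. Each vertex $v$ is within a bounded distance of a geodesic ray from $o$, and we let $z(v)\in Z$ be the endpoint of one such ray. We say that $v$ lies \emph{over} a subset of $Z$ if $z(v)$ belongs to that subset. In the language of fractal percolation, $v$ is a cell of generation $|v|$, with position $z(v)$ and size $t(v)$.

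Since $(v|z(v))_o\geq|v|-C$, inequality~(\ref{hyp}) shows that $(u|v)_o$ differs from $\min\{|u|,|v|,(z(u)|z(v))_o\}$ by a bounded amount. In other words,
\begin{equation}\label{coord}
c\,e^{-a(u|v)_o}\leq\rho(z(u),z(v))+t(u)+t(v)\leq C e^{-a(u|v)_o}.
\end{equation}

\begin{lemma}\label{lemma-geom}
\begin{itemize}
\item[(i)] For each $R\geq0$ there is an $A_R\geq1$ such that $\rho(z(w),z(v))\leq A_R\,t(w)$ whenever $w$ is within distance $R$ of a geodesic from $o$ to $v$.
\item[(ii)] For all $\xi\in Z$ and $j\geq0$, some vertex of level $j$ lies over $B(\xi,Ct_j)$.
\item[(iii)] For $0\leq i\leq j$, at most $C\Delta^{j-i}$ vertices of level $j$ lie over a given ball of radius $10t_i$. For $\lambda\geq1$, an $r$-separated subset of a ball of radius $\lambda r$ has at most $C\lambda^C$ points.
\item[(iv)] There are $D,C_1\geq1$ with the following property. Let $D<m\leq k/2$, and let $u,v$ be vertices of level $k$ such that $z(u)$ and $z(v)$ are at distance at most $t_{k-m}$ from $\eta\in Z$. Then $u$ and $v$ are joined by a path of length at most $3m$ which lies over $B(\eta,C_1t_{k-m})$, has levels in $[k-2m,k]$, and has no edge with both endpoints at level $k$.
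\end{itemize}
\end{lemma}

We call the path in (iv) a \emph{bridge}.

\medskip
\noindent{\bf Proof.} In (i) we have $(w|v)_o\geq|w|-R$, and~(\ref{coord}) applies. For (ii), take the vertex of level $j$ on a ray from $o$ to $\xi$.

Call a vertex on a geodesic from $o$ to $v$ an ancestor of $v$. By (i) and~(\ref{coord}), the level $i$ ancestors of the vertices over a ball of radius $10t_i$ are at mutual graph distances bounded by a constant $D$. This gives the first part of (iii). The second part follows, since by (ii) the points of an $r$-separated set correspond to distinct vertices of a level $j$ with $t_j$ comparable to $r$.

For (iv), go from $u$ and $v$ to ancestors of level $k-m$, and join these by a path of length at most $D$. The claim about positions follows from (i). \hfill QED

\medskip
The absence of local cut points enters only through the next result. The statement about annuli is established in the proof of Corollary~1.2 of~\cite{Ma}, which builds on~\cite{BK}.

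\begin{theorem}[\cite{BK,Ma}]\label{thm-annuli}
Under {\bf H}, the space $Z$ is locally connected, and there is an $L\geq1$ such that, for all $\xi\in Z$ and $r>0$, any two points of $A(\xi,r,2r)$ lie in a connected subset of $A(\xi,r/L,2Lr)$.
\end{theorem}

\section{Enhancement Percolation on Spheres}\label{sec-enh}

Throughout this section we fix $p\in(0,1)$ and assume that
\begin{equation}\label{assume}
\gamma(p)=1 .
\end{equation}
Constants may depend on $G$ and $p$. We also fix $k_0\geq0$ with $10t_{k_0}\leq\operatorname{diam}Z$. The edges of a set of vertices $W$ are those with both endpoints in $W$, and ``connected in $W$'' refers to open paths made of such edges.

\subsection{Crossings below a given level}

Our first lemma produces open paths that travel a distance much larger than $t_k$ along $Z$ while using only vertices of size at most $t_k$.

\begin{lemma}\label{lemma-cross}
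For every sufficiently large $n$ and every $\epsilon>0$ there is an $n'$ with the following property. Let $k\geq n+k_0$, $r=t_{k-n}$ and $\eta\in Z$. With probability at least $1-\epsilon$, there is an open path over $B(\eta,4r)$, with levels in $[k+1,k+n']$, from a vertex over $B(\eta,t_k)$ to a vertex not over $B(\eta,3r)$.
\end{lemma}

\noindent{\bf Proof.} Call a set of vertices a \emph{cap} if it contains $V\cap U$ for some open subset $U$ of the compactification $V\cup Z$ that meets $Z$. We first show that any two caps are a.s.\ joined by an open path.

We may assume that the caps are $V\cap U$ and $V\cap U'$ with $U,U'$ disjoint. Let $\pi$ be the probability that they are joined. The pairs of fixed points of infinite order elements of $\Gamma$ are dense in $Z\times Z$ \cite[8.2.G]{Gr}. Hence some $g\in\Gamma$ has its repelling point in $U$ and its attracting point in $U'$. After replacing $g$ by a power, we may assume that it maps $V\setminus U$, together with all neighbors of that set, into $U'$. The sets $X_j:=g^j(V\setminus U)$ and $Y_j:=g^j(V\cap U')$ then satisfy
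\[
X_0\supset Y_0\supset X_1\supset Y_1\supset\cdots,
\]
and every edge with an endpoint in $X_{j+1}$ has both endpoints in $Y_j$.

The event that $V\setminus X_j$ is joined to $Y_j$ has probability $\pi$. It depends only on the edges that have an endpoint in $X_j$ and an endpoint outside $Y_j$, so these events are independent for different $j$. For fixed $u\in V\cap U$ and $v\in V\cap U'$ we get $\tau_p(u,g^jv)\leq\pi^{j+1}$. Since $d_G(u,g^jv)$ grows at most linearly in $j$, assumption~(\ref{assume}) forces $\pi=1$.

To obtain a bound that is uniform in $k$ and $\eta$, we use caps of the form
\[
H(y,y'):=\{w\in V:(w|y')_y\leq C_0\},\qquad y,y'\in V.
\]
These are caps if the constant $C_0$ is large enough. Indeed, by translation we may take $y'=o$. Then $(w|o)_y=|y|-(w|y)_o$, and by~(\ref{hyp}) this is bounded by a constant for all $w$ in a neighborhood of $z(y)$.

As $Z$ is connected, there is an $\eta'$ with $\rho(\eta,\eta')=5r$. Let $b$ be a large constant, and let $y,y'$ be vertices of level $k+b$ given by Lemma~\ref{lemma-geom}(ii) for $\eta,\eta'$. By~(\ref{coord}) we have $|(y|y')_o-(k-n)|\leq C$, and so
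\[
(o|y')_y\geq b-C,\qquad d_G(y,y')\leq2(b+n)+C .
\]
Let $w\in H(y,y')$. If $b$ is large, then~(\ref{hyp}) with base point $y$ gives $(w|o)_y\leq C_0+\delta$, that is, $(w|y)_o\geq k+b-C_0-\delta$. By~(\ref{coord}), and again for $b$ large, $w$ has level greater than $k$ and lies over $B(\eta,t_k)$. In the same way, $H(y',y)$ lies over $B(\eta',t_k)$, which is disjoint from $B(\eta,3r)$.

For fixed $n$, only finitely many pairs $(y,y')$ arise up to translation. So for every $\epsilon'>0$ there is an $R'=R'(n,\epsilon')$ such that $H(y,y')$ and $H(y',y)$ are connected in $B_G(y,R')$ with probability at least $1-\epsilon'$. Put $n':=b+R'$.

Finally, let ${\cal M}$ be the event that all edges incident to level $k$ vertices over $B(\eta,4r)$ are closed. This event plays the role of complete retention in~\cite{BC}. By Lemma~\ref{lemma-geom}(iii), $\P_p({\cal M})\geq c(n)>0$. Suppose that ${\cal M}$ occurs and that the two caps are connected in $B_G(y,R')$. Follow the connecting path from $H(y,y')$ to its first vertex not over $B(\eta,3r)$. A step between vertices of level at least $k$ changes the position by at most $A_1t_k$, which is less than $r$ for large $n$. Hence this part of the path stays over $B(\eta,4r)$ and cannot reach level $k$. Thus the event ${\cal X}$ described in the lemma occurs.

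Since ${\cal X}$ and ${\cal M}$ depend on disjoint sets of edges, $\P_p({\cal X}^c)\,c(n)\leq\epsilon'$. It remains to take $\epsilon'=\epsilon\,c(n)$. \hfill QED

\subsection{Crossings return to the sphere}

We have no control on the depth $n'$ in Lemma~\ref{lemma-cross}. A priori, the crossings could stay so far from level $k$ that edges near that level are of no use in joining them. The next lemma excludes this, with constants that do not depend on the depth.

\begin{lemma}\label{lemma-climb}
There are $c,C>0$ with the following property. Let $0\leq k\leq k'$, $\eta\in Z$ and $s>0$. Let $W$ be a set of vertices with levels in $[k,k']$ that contains all vertices of these levels over $B(\eta,s)$. Let $S\subset W$ have no vertex over $B(\eta,s/2)$. Then the probability that $S$ is connected in $W$ to some vertex over $B(\eta,s/8)$, but to no vertex of level $k$ over $B(\eta,s/2)$, is at most $Ce^{-cs/t_k}$.
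\end{lemma}

The idea is that climbing $h$ levels toward $o$ has a cost that is subexponential in $h$, while a cluster made of vertices of level $j+h$ gets about $e^{ah}$ attempts as it advances by $t_j$.

\medskip
\noindent{\bf Proof.} We start with a single attempt. By~(\ref{assume}) there is an $\ell\geq1$ with $\kappa_p(\ell)>e^{-a\ell/2}$. We can then choose $R\geq\ell$ such that any $u,u'$ with $d_G(u,u')\leq\ell$ are connected in $B_G(u,R)$ with probability at least $e^{-a\ell/2}$. Put $A:=A_R$, and fix $K>A$ and $h\geq1$ so large that
\begin{equation}\label{choice}
(K-A)e^a>K+A,\qquad q:=p^{R+1}e^{-a(h+\ell)/2}\geq2e^{-ah}.
\end{equation}
For a vertex $v$ and $0\leq j<|v|$, let
\[
Q(v,j):=\{v\}\cup\{w:\ j\leq|w|<|v|,\ \rho(z(w),z(v))\leq A\,t(w)\},
\]
and let ${\cal U}(v,j)$ be the event that $v$ is connected in $Q(v,j)$ to a vertex of level $j$. We claim that
\begin{equation}\label{attempt}
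\P_p({\cal U}(v,j))\geq q\qquad\text{if } j<|v|\leq j+h .
\end{equation}
To see this, follow a geodesic from $v$ toward $o$ until it reaches level $j$. Require its first $R+1$ edges (all of them, if there are fewer) to be open. Cut the rest into at most $\lceil h/\ell\rceil$ segments of length at most $\ell$. Require the endpoints of each segment to be connected in the ball of radius $R$ around its first endpoint. These balls only contain vertices of level less than $|v|$. By Lemma~\ref{lemma-geom}(i), the resulting open path, stopped on first reaching level $j$, stays in $Q(v,j)$. The Harris inequality gives~(\ref{attempt}).

We now reveal the configuration in increasing order of the function
\[
\psi(v):=K\,t(v)-\rho(z(v),\eta).
\]
For $w\in Q(v,j)$, the number $\psi(w)+\rho(z(v),\eta)$ lies between $(K-A)t(w)$ and $(K+A)t(w)$. By~(\ref{choice}), for $w,w'\in Q(v,j)$ we therefore have
\begin{equation}\label{order}
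|w'|<|w|\ \Longrightarrow\ \psi(w')>\psi(w),\qquad\text{and}\qquad\psi(v)\leq\psi(w)\leq\psi(v)+2Kt_j .
\end{equation}

We may assume that $s\geq8Kt_k$, since otherwise the lemma holds with a large $C$. Let $\sigma_0:=Kt_k-s/2$ and $\sigma_1:=-s/8$, so that $\sigma_1-\sigma_0\geq s/4$. Note that $\psi\leq\sigma_0$ on $S$. For $\sigma\geq\sigma_0$, let ${\cal F}_\sigma$ be the $\sigma$-algebra generated by the edges of $W$ with at least one endpoint in $\{\psi\leq\sigma\}$. Let the \emph{front} $F_\sigma$ be the set of $v\in W$ with $\psi(v)>\sigma$ that are joined to $S$ by an open path in $W$ all of whose other vertices satisfy $\psi\leq\sigma$. The front is ${\cal F}_\sigma$-measurable and is a right-continuous step function of $\sigma$.

Let $v\in F_\sigma$ and $k\leq j<|v|$. We need three facts.
\begin{itemize}
\item[(1)] Since $\psi(v)>\sigma_0$, the vertex $v$ lies over $B(\eta,s/2)$. In particular $Q(v,j)\subset W$.
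\item[(2)] By~(\ref{order}), $\psi>\sigma$ on $Q(v,j)$. So ${\cal U}(v,j)$ is independent of ${\cal F}_\sigma$.
\item[(3)] If ${\cal U}(v,j)$ occurs, then $F_{\tilde\sigma}$ contains a vertex of level $j$ for some $\tilde\sigma\in[\sigma,\sigma+4Kt_j]$.
\end{itemize}
To check (3), stop the open path in $Q(v,j)$ at its first vertex $w$ of level $j$, and let $\tilde\sigma$ be the maximum of $\psi$ over the vertices preceding $w$. By~(\ref{order}), $\sigma<\tilde\sigma<\psi(w)\leq\psi(v)+2Kt_j$, so $w\in F_{\tilde\sigma}$. Moreover $v$ has a neighbor with $\psi\leq\sigma$, and Lemma~\ref{lemma-geom}(i) gives $\psi(v)\leq\sigma+(K+A)t(v)\leq\sigma+2Kt_j$.

For $j\geq k$ and $\sigma\in[\sigma_0,\sigma_1]$, let $T_j(\sigma)$ be the first time in $[\sigma,\sigma_1]$ at which the front is empty or contains a vertex of level at most $j$. If there is no such time, let $T_j(\sigma):=\sigma_1$. Define
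\[
e_j:=\sup_{\sigma\in[\sigma_0,\sigma_1]}\big\|\,\E_p[\,T_j(\sigma)-\sigma\mid{\cal F}_\sigma]\,\big\|_\infty .
\]
These numbers are finite, and $e_j=0$ for $j\geq k'$. As $W$ is finite, each stopping time takes finitely many values, so conditional bounds at fixed times also hold at stopping times.

Fix $\sigma$, and put $\sigma':=T_{j+h}(\sigma)$ and $\sigma'':=\min\{\sigma'+4Kt_j,\sigma_1\}$. Either $T_j(\sigma)=\sigma'$, or $F_{\sigma'}$ contains a vertex $v$ with $j<|v|\leq j+h$. By (2), (3) and~(\ref{attempt}), in both cases
\[
\P_p\big(T_j(\sigma)\leq\sigma''\mid{\cal F}_{\sigma'}\big)\geq q .
\]
The complementary event belongs to ${\cal F}_{\sigma''}$, and on it $T_j(\sigma)=T_j(\sigma'')$. Hence
\[
e_j\leq e_{j+h}+4Kt_j+(1-q)\,e_j ,
\]
that is, $e_j\leq(e_{j+h}+4Kt_j)/q$. Iterating and using~(\ref{choice}), we find
\[
e_k\leq\frac{4Kt_k}{q}\sum_{i\geq0}\Big(\frac{e^{-ah}}{q}\Big)^i\leq\frac{8Kt_k}{q}.
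\]
By Markov's inequality, $T_k(\sigma)>\sigma+16Kt_k/q$ has conditional probability at most $1/2$ given ${\cal F}_\sigma$. Applying this on consecutive intervals of length $16Kt_k/q$ gives
\begin{equation}\label{tail}
\P_p\big(T_k(\sigma_0)=\sigma_1\big)\leq Ce^{-cs/t_k}.
\end{equation}

Suppose now that the event in the lemma occurs. A vertex over $B(\eta,s/8)$ has $\psi>\sigma_1$, so the front is nonempty throughout $[\sigma_0,\sigma_1]$. By (1), it never contains a vertex of level $k$. Thus $T_k(\sigma_0)=\sigma_1$, and~(\ref{tail}) completes the proof. \hfill QED

\subsection{The enhancement}

Let $n$ be large, let $n'\geq1$ and $k\geq n+k_0$, and set
\[
m:=\lfloor\sqrt n\rfloor,\qquad s:=t_{k-m},\qquad r:=t_{k-n},
\]
so that $t_k\ll s\ll r$. A vertex $v$ of level $k$ is \emph{long} if an open path with levels in $[k,k+n']$ joins it to a vertex $w$ with $\rho(z(v),z(w))\geq r$. By stopping the path at the first such $w$, we may assume that it lies over $B(z(v),2r)$.

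For $\xi\in Z$, let $W^+(\xi)$ be the set of vertices over $B(\xi,10r)$ with levels in $[k-n,k+n']$. We say that $\xi$ is \emph{good} if, for every $\eta\in B(\xi,r)$, there is a long vertex over $B(\eta,s)$, and all long vertices over $B(\eta,s)$ are connected to each other in $W^+(\xi)$. This event depends only on the edges of $W^+(\xi)$.

\begin{lemma}\label{lemma-good}
For every $\epsilon>0$ there are $n$ and $n'$ such that $\P_p(\xi\text{ is good})\geq1-\epsilon$ for all $k\geq n+k_0$ and all $\xi\in Z$.
\end{lemma}

\noindent{\bf Proof.} Given $n$, take $n'$ from Lemma~\ref{lemma-cross} with error probability $e^{-n^2}$. All estimates below hold for large $n$, uniformly in $k$ and $\xi$.

Let $W$ be the set of vertices of $W^+:=W^+(\xi)$ with level at least $k$. A \emph{piece} is a cluster of the configuration restricted to $W$ that contains a vertex of level $k$ and whose image under $z$ has diameter at least $r$. There are at most $C\Delta^n$ pieces, and every long vertex over $B(\xi,6r)$ belongs to one. Consider the following two properties of the configuration in $W$.
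\begin{itemize}
\item[(a)] For every $\eta\in B(\xi,5r)$ there is a long vertex over $B(\eta,s)$.
\item[(b)] If a piece contains a vertex $w$ over $B(\xi,5r)$, then it contains a vertex of level $k$ over $B(z(w),s)$.
\end{itemize}
To estimate their probability, let $\eta$ run through a maximal $s/8$-separated subset of $B(\xi,5r)$, which has at most $C^n$ points. For (a), apply Lemma~\ref{lemma-cross} at $\eta$, together with Lemma~\ref{lemma-climb} for the set $S$ of vertices of $W$ not over $B(\eta,3r)$. For (b), apply Lemma~\ref{lemma-climb} with $S=\{v\}$, for each level $k$ vertex $v\in W$ not over $B(\eta,s/2)$. A union bound shows that (a) and (b) hold except with probability
\begin{equation}\label{error1}
C^n\big(e^{-n^2}+\exp(-ce^{am})\big),
\end{equation}
which tends to $0$. From now on we condition on a configuration in $W$ that satisfies (a) and (b).

The enhancement is supplied by the edges of $W^+$ that are not edges of $W$. Let $J:=n^2$. Since $1-(1-p/J)^J\leq p$, we may assume that the open edges among them include the union of $J$ independent percolation configurations $\omega_1,\ldots,\omega_J$ of density $p/J$, independent of the configuration in $W$. For $0\leq j\leq J$, two pieces are in the same \emph{$j$-class} if they are connected by open edges of $W$ and edges of $\omega_1,\ldots,\omega_j$.

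For a $j$-class $P$, let $Z_P$ be the union of the closed balls of radius $s$ centered at the positions of the level $k$ vertices of the pieces in $P$. A \emph{contact} of $P$ is a point of $Z_P\cap Z_{P'}$, for some $j$-class $P'\neq P$. We claim that contacts are never isolated:
\begin{equation}\label{perfect}
\begin{gathered}
\text{if $\eta\in B(\xi,3r)$ is a contact of $P$ and $s\leq x\leq r/(2L)$,}\\
\text{then $P$ has a contact in $A(\eta,x/L,2Lx)$.}
\end{gathered}
\end{equation}
Indeed, let $\eta\in Z_P\cap Z_{P'}$. Each of the two classes contains a piece with one position at distance at most $s$ from $\eta$ and another at distance at least $r/2$. Along an edge of $W$ the position changes by at most $A_1t_k\leq s$. So both pieces have a vertex over $A(\eta,x,2x)$, and by (b) both $Z_P$ and $Z_{P'}$ meet this annulus. Theorem~\ref{thm-annuli} gives a connected subset of $A(\eta,x/L,2Lx)\subset B(\xi,4r)$ that meets $Z_P$ and $Z_{P'}$. By (a), it is covered by the two closed sets $Z_P$ and $\bigcup_{P''\neq P}Z_{P''}$. It therefore meets their intersection, which proves~(\ref{perfect}).

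Now let $\eta\in B(\xi,2r)$ be a contact of $P$, and put
\[
x_i:=\frac{r}{4LJ}\,(5L^2)^{-i},\qquad i\geq0 .
\]
Start from the set $\{\eta\}$. At step $i=0,1,\ldots$, use~(\ref{perfect}) with $x=x_i$ to add one new contact for each contact already present. By induction, after step $i$ we have $2^{i+1}$ contacts, which are $x_i/L$-separated and lie in $B(\eta,r/J)$. We continue as long as $x_i/L\geq2C_1s$. Since $r/s=e^{a(n-m)}$, we end with at least $2^{cn}$ contacts of $P$ in $B(\eta,r/J)$ that are $2C_1s$-separated.

At each of these contacts, Lemma~\ref{lemma-geom}(iv) gives a bridge from $P$ to another $j$-class sharing that contact. The bridges are disjoint, lie in $W^+$ and use no edge of $W$. They can be chosen as functions of the configuration in $W$ and of $\omega_1,\ldots,\omega_j$. The conditional probability that none of them is open in $\omega_{j+1}$ is thus at most
\begin{equation}\label{error2}
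\exp\big(-2^{cn}(p/n^2)^{3\sqrt n}\,\big).
\end{equation}

Let $B_j:=B(\xi,(2-j/J)r)$. For each $j<J$ and each $j$-class with a contact in $B_{j+1}$, select one such contact and apply the construction above. The bound~(\ref{error2}) still tends to $0$ after multiplication by $CJ\Delta^n$. Hence, with probability tending to $1$, the following holds for all $j<J$: every $j$-class with a contact in $B_{j+1}$ is joined by $\omega_{j+1}$ to a different $j$-class with a contact in $B_j$.

Assume this, and let $N_j$ be the number of $j$-classes with a contact in $B_j$. A $(j+1)$-class with a contact in $B_{j+1}$ contains a $j$-class with the same contact. It therefore contains at least two of the classes counted by $N_j$. So $N_{j+1}\leq N_j/2$, and
\[
N_J\leq2^{-n^2}C\Delta^n<1 .
\]
No $J$-class has a contact in $B(\xi,r)$. This means that, for each $\eta\in B(\xi,r)$, all long vertices over $B(\eta,s)$ belong to pieces of one $J$-class. Together with (a), this shows that $\xi$ is good. \hfill QED

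\section{Proofs of Theorems~\ref{thm-main} and~\ref{thm-decay}}

\subsection{Proof of Theorem~\ref{thm-decay}}

We rely on two known results.

\begin{theorem}[\cite{BB}, \cite{LS}]\label{thm-known}
Every Cayley graph of a finitely presented one-ended group has $p_u<1$. On every infinite Cayley graph, $\inf_{u,v}\tau_p(u,v)>0$ implies that there is $\P_p$-a.s.\ exactly one infinite cluster.
\end{theorem}

The first statement applies under {\bf H}, since hyperbolic groups are finitely presented and a nonempty connected boundary means that there is one end. We also need to know that a high density of good points connects $Z$, however small $r$ is. This is the content of the next lemma, which holds for every value of $p$ and is proved in Appendix~A.

\begin{lemma}\label{lemma-peierls}
There is an $\epsilon_0>0$, depending only on $(Z,\rho)$, with the following property. Let $r>0$ and let $X$ be a maximal $r$-separated subset of $Z$. Suppose that each $\xi\in X$ is declared good on an event of probability at least $1-\epsilon_0$ which depends only on edges with both endpoints over $B(\xi,10r)$. Let $O$ be the union of the balls $B(\xi,r)$ with $\xi\in X$ good. Then any two given points of $Z$ lie in the same connected component of $O$ with probability at least $1/2$.
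\end{lemma}

\noindent{\bf Proof of Theorem~\ref{thm-decay}.} We have $0<p_c\leq p_u<1$. By~(\ref{gamma}) and monotonicity in $p$, it suffices to show that $\gamma(p_u)<1$. Suppose instead that $\gamma(p_u)=1$, so that Section~\ref{sec-enh} applies with $p=p_u$.

Fix $n$ and $n'$ from Lemma~\ref{lemma-good} with $\epsilon=\epsilon_0/2$. By Lemma~\ref{lemma-geom}(iii), the number of edges of $W^+(\xi)$ is bounded by a constant $N$ that does not depend on $k$ or $\xi$. The probability of an event determined by $N$ edges is an $N$-Lipschitz function of the density. We can therefore choose $p'\in(0,p_u)$ such that
\[
\P_{p'}(\xi\text{ is good})\geq1-\epsilon_0\qquad\text{for all }k\geq n+k_0\text{ and }\xi\in Z .
\]

Fix $k\geq n+k_0$, and form the set $O$ of Lemma~\ref{lemma-peierls} with $r=t_{k-n}$. For $\eta\in O$, there is exactly one cluster ${\cal C}(\eta)$ of $G$ that contains long vertices over $B(\eta,s)$. A vertex over $B(\eta,s)$ is also over $B(\eta',s)$ for all $\eta'$ close enough to $\eta$. So ${\cal C}(\eta)$ is locally constant, and hence constant on each component of $O$.

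Let $u,v$ be vertices of level $k$. By Lemma~\ref{lemma-peierls}, with $\P_{p'}$-probability at least $1/2$ a single cluster contains a level $k$ vertex over $B(z(u),s)$ and a level $k$ vertex over $B(z(v),s)$. By Lemma~\ref{lemma-geom}(iv), this cluster meets $B_G(u,3m)$ and $B_G(v,3m)$. The existence of an open path between these two balls is an increasing event, and so is the event that all their edges are open. The Harris inequality gives
\begin{equation}\label{lro}
\tau_{p'}(u,v)\geq c',
\end{equation}
where $c'>0$ does not depend on $k$, $u$ or $v$.

Any two vertices at distance $2k$ can be translated so that the midpoint of a geodesic between them is $o$, and then both have level $k$. Hence~(\ref{lro}) holds for all pairs at a sufficiently large even distance. Odd distances cost one more factor $p'$, and for bounded distances we use $\tau_{p'}(u,v)\geq(p')^{d_G(u,v)}$. Thus $\inf_{u,v}\tau_{p'}(u,v)>0$. By Theorem~\ref{thm-known} there is a unique infinite cluster at $p'$, which contradicts $p'<p_u$. \hfill QED

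\subsection{Proof of Theorem~\ref{thm-main}}

The existence of infinite clusters at $p_u$ comes from the following theorem of Hutchcroft.

\begin{theorem}[\cite{H2}]\label{thm-hut}
Every Cayley graph of a non-elementary hyperbolic group satisfies $p_c<p_u$.
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{thm-main} and Corollary~\ref{cor-jump}.} By Theorem~\ref{thm-hut}, $\theta(p_u)>0$. If $p\geq p_u$ and the infinite cluster is $\P_p$-a.s.\ unique, then the Harris inequality gives
\begin{equation}\label{unique}
\tau_p(u,v)\geq\theta(p)^2\geq\theta(p_u)^2\qquad\text{for all }u,v\in V .
\end{equation}
Theorem~\ref{thm-decay} rules this out for $p=p_u$. The number of infinite clusters at $p_u$ is therefore neither $0$ nor $1$, so it is infinite.

For $p>p_u$, inequality~(\ref{unique}) does hold, so $\gamma(p)=1$, whereas $\gamma(p_u)<1$. Finally, by Theorem~\ref{thm-decay} there are $u,v$ with $\tau_{p_u}(u,v)<\theta(p_u)^2$. For any such pair, (\ref{unique}) shows that $\tau_p(u,v)$ jumps at $p_u$. \hfill QED

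\appendix
\section*{Appendix A}

Here we prove Lemma~\ref{lemma-peierls}. The argument is a multiscale estimate of a standard kind; see, for instance, \cite{CT} for a version on general graphs. Constants in this appendix depend only on $(Z,\rho)$.

For $j\geq0$, let $r_j:=10r\,(20L^2)^j$ and let $X_j$ be a maximal $r_j$-separated subset of $Z$. For $\xi\in X_0$, let ${\cal E}_0(\xi)$ be the event that $B(\xi,r_0)$ is not contained in $O$. For $\xi\in X_{j+1}$, let ${\cal E}_{j+1}(\xi)$ be the event that ${\cal E}_j(\xi')$ and ${\cal E}_j(\xi'')$ both occur for some $\xi',\xi''\in X_j\cap B(\xi,3r_{j+1})$ with $\rho(\xi',\xi'')\geq8r_j$.

By induction, ${\cal E}_j(\xi)$ depends only on edges over $B(\xi,4r_j)$. The two events in the definition of ${\cal E}_{j+1}(\xi)$ are therefore independent. Let $q_j$ be the largest of the probabilities of the events ${\cal E}_j(\xi)$. By Lemma~\ref{lemma-geom}(iii), $q_0\leq C\epsilon_0$ and $q_{j+1}\leq Cq_j^2$. With a larger $C$, this gives
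\begin{equation}\label{double}
q_j\leq(C\epsilon_0)^{2^j}.
\end{equation}

Let $\zeta,\zeta'\in Z$. We claim that, if they are not in the same component of $O$, then ${\cal E}_j(\xi)$ occurs for some $j\geq0$ and some $\xi\in X_j$ within distance $2r_{j+1}$ of $\{\zeta,\zeta'\}$. If one of the two points is outside $O$, we can take $j=0$.

Otherwise, let $O_1$ be the component of $O$ containing $\zeta$, and let $O_2$ be the component of $Z\setminus\overline{O_1}$ containing $\zeta'$. Components of open sets are open, because $Z$ is locally connected. The set $Y:=\partial O_2$ is nonempty, because $Z$ is connected, and it satisfies $Y\subset\partial O_1\subset Z\setminus O$. Let $x_*>0$ be the distance from $Y$ to $\{\zeta,\zeta'\}$.

Take $\eta\in Y$ and $0<x\leq x_*$. Each of the connected sets $O_1$ and $O_2$ has points arbitrarily close to $\eta$, and a point at distance at least $x$ from $\eta$. So both meet $A(\eta,x,2x)$. By Theorem~\ref{thm-annuli}, some connected subset of $A(\eta,x/L,2Lx)$ meets $O_2$ and its complement. Hence
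\begin{equation}\label{perfect2}
Y\cap A(\eta,x/L,2Lx)\neq\emptyset .
\end{equation}

It follows that ${\cal E}_j(\xi)$ occurs for every $\xi\in X_j$ such that $B(\xi,r_j)$ meets $Y$, provided that $j=0$ or $r_j\leq x_*$. This is clear for $j=0$. For the step from $j$ to $j+1$, take $\eta\in Y\cap B(\xi,r_{j+1})$. Applying~(\ref{perfect2}) with $x=r_{j+1}/(2L)$, we find $\eta'\in Y$ with $10r_j\leq\rho(\eta,\eta')\leq r_{j+1}$. Points $\xi',\xi''\in X_j$ at distance less than $r_j$ from $\eta$ and $\eta'$, respectively, then show that ${\cal E}_{j+1}(\xi)$ occurs.

Now let $j$ be the largest index with $r_j\leq x_*$, or $0$ if there is none, so that $x_*<r_{j+1}$. Choose $\xi\in X_j$ at distance less than $r_j$ from a point of $Y$ closest to $\{\zeta,\zeta'\}$. This $\xi$ has the properties required in the claim.

For each $j$ there are at most $C$ points of $X_j$ within distance $2r_{j+1}$ of $\{\zeta,\zeta'\}$. By~(\ref{double}), the probability that $\zeta$ and $\zeta'$ are not in the same component of $O$ is at most $C\sum_{j\geq0}(C\epsilon_0)^{2^j}$. This is less than $1/2$ if $\epsilon_0$ is small enough. \hfill QED

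\end{document}
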